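\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{introTheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{para}[theorem]{}

\newcommand{\R}{\mathbf R}
\newcommand{\B}{\mathbf B}
\newcommand{\Hm}{\mathscr H}
\newcommand{\En}{\mathcal E}
\newcommand{\weight}{\mathbin{\vrule height 1.6ex depth 0pt width 0.14ex\vrule height 0.14ex depth 0pt width 1.3ex}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spt}{spt}

\title{Parabolic rectifiability of flame fronts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study limits of the equation $\partial_t u_\varepsilon=\Delta u_\varepsilon-\beta_\varepsilon(u_\varepsilon)$ of combustion theory on $\R^n$, with no assumption of non-degeneracy, stability or monotonicity. We show that the whole topological free boundary has locally finite $(n+1)$-dimensional parabolic Hausdorff measure and is parabolic rectifiable, and that its degenerate part has parabolic dimension at most $n$.

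It follows that the residual measure in Weiss's 2003 description of the limit equation vanishes. This answers, for the time-dependent problem, the questions which Kriventsov and Weiss settled for stationary solutions.
\end{abstract}

\begin{tabular}{ l p{9cm} }
\textbf{MSC 2020} & 35R35, 35K57, 35B25, 28A75 \\
\textbf{Keywords} & flame propagation, parabolic Bernoulli problem, frequency, parabolic rectifiability
\end{tabular}

\bigskip

Let $J\subset\R$ be an open interval and $n\ge1$. Let $\beta$ be a Lipschitz function on $\R$ which is positive on $(0,1)$, vanishes elsewhere, and has integral $1/2$, and put $\beta_\varepsilon(s)=\varepsilon^{-1}\beta(s/\varepsilon)$. Non-negative solutions of
\begin{equation}\label{eq:eps}
\partial_tu_\varepsilon=\Delta u_\varepsilon-\beta_\varepsilon(u_\varepsilon)\quad\text{in }J\times\R^n
\end{equation}
model flames with high activation energy. As $\varepsilon\downarrow0$ one formally obtains the problem of Caffarelli and V\'azquez \cite{CV},
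\[
\partial_tu=\Delta u\ \text{ in }\{u>0\},\qquad|\nabla u|=1\ \text{ on }\Gamma=(J\times\R^n)\cap\partial\{u>0\}.
\]
Every limit $u$ of a uniformly bounded sequence of solutions, paired with a suitable characteristic function $\chi$, is a \emph{variational solution} (see \ref{def:solution} and \ref{para:limits}). Our first result concerns the flame front $\Gamma$, measured in the parabolic metric $\rho$, for which space-time has dimension $n+2$.

\begin{introTheorem}\label{thm:A}
If $(u,\chi)$ is a variational solution on $J\times\R^n$, then $\Gamma$ has locally finite $\Hm^{n+1}_\rho$ measure and is a (vertical) parabolic $(n+1)$-rectifiable set.
\end{introTheorem}

Rectifiability is meant in the sense of Mattila \cite{Ma}, which is recalled in \ref{subsec:rect}.

The second result describes the blow-ups, defined in \ref{para:blowup}. Let $\Gamma_1$ be the set of points of $\Gamma$ at which $((x\cdot e)^+,\mathbf 1_{\{x\cdot e>0\}})$ is a blow-up for some unit vector $e$. Let $\Gamma_2$ be the set of $z\in\Gamma$ at which the blow-up is unique and has the form
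\[
(\theta(z)\,|x\cdot e(z)|,\ 1),\qquad\theta(z)>0,\quad|e(z)|=1.
\]
We write $S=\Gamma\setminus(\Gamma_1\cup\Gamma_2)$, and $A(t)=\{x:(t,x)\in A\}$ for the time slices of a set $A$.

\begin{introTheorem}\label{thm:B}
If $(u,\chi)$ is a variational solution on $J\times\R^n$, then $S$ has parabolic Hausdorff dimension at most $n$. For almost every $t$, the set $S(t)$ has Hausdorff dimension at most $n-2$, and is empty if $n=1$. Moreover, the blow-up is unique at $\Hm_\rho^{n+1}$ almost every point of $\Gamma$.
\end{introTheorem}

The set $S$ contains all \emph{degenerate} points, that is, the points of $\Gamma$ at which $u$ blows up to $0$. For $n\ge2$ the dimension bound is sharp among variational solutions, as is shown by $u=e^{-2t}|\sin x_1\sin x_2|$, $\chi=1$. From these two theorems we identify the limit equation.

\begin{introTheorem}\label{thm:C}
If $(u,\chi)$ is a variational solution on $J\times\R^n$, then
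\[
\Delta u-\partial_tu=\big(\Hm^{n-1}\weight\Gamma_1(t)+2\theta\,\Hm^{n-1}\weight\Gamma_2(t)\big)\,dt .
\]
Furthermore, $\chi=\mathbf 1_{\{u>0\}}$ at almost every $(t,x)$ such that $u(t,\cdot)\not\equiv0$.
\end{introTheorem}

We now compare this with earlier work. For limits of the Cauchy problem for \eqref{eq:eps}, Weiss \cite{We} showed that the non-degenerate part of the front is rectifiable in almost every time slice. He obtained the formula of \textbf{Theorem \ref{thm:C}} with a third term, a measure $\lambda(t)$ carried by the degenerate points. His work left open how large the degenerate set can be, and whether $\lambda(t)$ vanishes. Andersson and Weiss \cite{AW} proved regularity near points where the front is flat with the zero phase on one side. Kriventsov and Weiss \cite{KW} answered both questions for stationary solutions, by combining a frequency formula with the method of Naber and Valtorta \cite{NV}. They proved that the free boundary is rectifiable with locally finite $\Hm^{n-1}$ measure, and identified $\Delta u$.

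As far as we know, the time-dependent questions have remained open. The dimension bound of \textbf{Theorem \ref{thm:B}} appears to be new even for stationary solutions, where it lowers the known bound for the degenerate set from $n-1$ to $n-2$. We point out that \cite{KW} is a local theory, whereas our solutions, like those of \cite{We}, are defined on all of $\R^n$.

Our approach comes from the work of Liu and Workman \cite{LW} on the Brakke flow. They treat the flow as a single measure in space-time and blow it up at points where the tangent plane is approximately continuous. Self-similarity and a clearing out lemma then trap the support in thin parabolic cones. This gives rectifiability, and differentiation of measures gives a formula for the measure. We apply their scheme to $\mu=\Delta u-\partial_tu$, with the density of $\nabla\chi$ with respect to $\mu$ in the role of the tangent plane.

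The obstacle is that $\mu$, unlike the measure of an integral Brakke flow, has no lower density bound. The degenerate points lie in the set $\Sigma$ where Weiss's density takes its largest value. On $\Sigma$ there is a monotone frequency $1+f$, with $f\ge0$, which is the Gaussian version (in the manner of Poon \cite{Po}) of the frequency in \cite{VW,KW}. Our main estimate, \ref{prop:drop}, says roughly that $f$ is bounded by the power $3/4$ of its own oscillation on any subset of $\Sigma$ which looks more than $n$-dimensional at a given scale. It rests on an identity modelled on Simon's estimates near cylindrical cones \cite{Si93}. Inequalities of \L ojasiewicz type were applied to singular sets in \cite{Si95}. We iterate the estimate by counting scales as Cheeger and Naber do \cite{CN}. Outside a set of dimension $n$, the function $f$ then decays fast enough for the blow-up to be unique and non-zero. The same count bounds the measure of $\Sigma$, so we need no Reifenberg theorem, whether Euclidean \cite{NV} or parabolic \cite{Ko}.

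The paper is arranged as follows. Notation is fixed in \ref{subsec:notation}, and facts on parabolic rectifiability are gathered in \ref{subsec:rect}. In \ref{subsec:solutions} we define variational solutions and establish their basic properties. Section \ref{sec:frequency} treats the set $\Sigma$, and the three theorems are proved in section \ref{sec:final}.

\section{Preliminaries}

\subsection{Notation}\label{subsec:notation}

\begin{para}[Parabolic space]
Points of $\R\times\R^n$ are written $z=(t,x)$. The operators $\nabla$, $\dv$ and $\Delta$ act in $x$, and $u_t=\partial_tu$. We use the metric
\[
\rho((t,x),(s,y))=\max\{|t-s|^{1/2},|x-y|\},
\]
its closed balls $\B(z,r)$, its Hausdorff measures $\Hm^s_\rho$, and its Hausdorff dimension $\dim_\rho$. Euclidean Hausdorff measure on $\R^n$ is $\Hm^s$. We let $\sigma$ be the multiple of $\Hm_\rho^{n+1}$ which agrees with Lebesgue measure on the hyperplanes $\R\times e^\perp$, and put $\omega=\sigma(\B(0,1)\cap(\R\times e^\perp))$. Once a unit vector $e$ has been chosen, $x'$ and $\nabla'$ denote the components of $x$ and $\nabla$ orthogonal to $e$.
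\end{para}

\begin{para}[Measures]\label{para:measures}
The Besicovitch covering theorem holds for the balls $\B(z,r)$, by \cite{It}. Hence so do the theorems on differentiation of Radon measures and on Lebesgue points \cite[2.9]{Fe}; see \cite{LW}. If $\nu$ is a Radon measure and $\limsup_{r\downarrow0}r^{-s}\nu(\B(z,r))\ge c>0$ on a Borel set $A$, then $\Hm^s_\rho(A)\le Cc^{-1}\nu(A)$, by \cite[2.10.19]{Fe}. A set of diameter $d$ lies in a time interval of length $d^2$, and so
\begin{equation}\label{eq:slice}
\int^*\Hm^{s-2}(A(t))\,dt\le C\,\Hm_\rho^s(A)\qquad\text{for }s\ge2.
\end{equation}
\end{para}

\begin{para}[Gaussian norms]
For $z=(t_0,x_0)$ and $\tau=t_0-t>0$ we put
\[
G_z(t,x)=(4\pi\tau)^{-n/2}e^{-|x-x_0|^2/4\tau},\qquad Z_z=(x-x_0)\cdot\nabla+2(t-t_0)\partial_t,
\]
\[
\|g\|_{z,\tau}^2=\frac1{2\tau}\int(g^2G_z)(t_0-\tau,x)\,dx .
\]
The corresponding inner product is $\langle\cdot,\cdot\rangle_{z,\tau}$. Subscripts are dropped when they are clear.
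\end{para}

\subsection{Parabolic Rectifiability}\label{subsec:rect}

\begin{definition}[\cite{Ma}]
An \emph{$\ell$-graph} is a set $\{(t,x'+g(t,x')e):(t,x')\in A\}$, where $e$ is a unit vector, $A\subset\R\times e^\perp$, and $g\colon A\to\R$ is $\ell$-Lipschitz for $\rho$. A set is \emph{(vertical) parabolic $(n+1)$-rectifiable} if, for each $\ell>0$, countably many $\ell$-graphs cover $\sigma$ almost all of it.
\end{definition}

The next two lemmas are of a standard kind; compare \cite{Ma,LW}.

\begin{lemma}\label{lem:cone}
Suppose that for each $z=(t,x)\in E$ there is a unit vector $e(z)$ with $(y-x)\cdot e(z)=o(\rho(\zeta,z))$ as $\zeta=(s,y)\to z$ in $E$. Then $E$ is parabolic $(n+1)$-rectifiable.
\end{lemma}

\begin{proof}
Fix $0<a<1$ and a dense sequence of unit vectors $e_i$. Let $E_{ij}$ consist of those $z\in E$ with $|(y-x)\cdot e_i|\le a\rho(\zeta,z)$ for all $\zeta\in E\cap\B(z,1/j)$. These sets cover $E$. A subset of $E_{ij}$ of diameter at most $1/j$ is an $a/(1-a)$-graph.
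\end{proof}

\begin{lemma}\label{lem:area}
Suppose $E$ is a parabolic $(n+1)$-rectifiable Borel set, and $\sigma\weight E$ is locally finite in $J\times\R^n$. Then $\sigma\weight E=(\Hm^{n-1}\weight E(t))\,dt$, and $r^{-n-1}\sigma(E\cap\B(z,r))\to\omega$ as $r\downarrow0$ for $\sigma$ almost all $z\in E$.
\end{lemma}

\begin{proof}
By \eqref{eq:slice} we may discard $\sigma$ null sets. Split $E$ into disjoint Borel $\ell$-graphs $E_i$. The projection $\mathbf p$ of $E_i$ to its base hyperplane does not increase distances, and shrinks them by a factor of at most $1+\ell$. This holds for $\rho$ and in each time slice. So for Borel $A\subset E_i$, both $\sigma(A)$ and $\int\Hm^{n-1}(A(t))\,dt$ lie between $\sigma(\mathbf pA)$ and $(1+\ell)^{n+1}\sigma(\mathbf pA)$.

For almost every $z\in E_i$, the set $E_i$ has density one at $z$ for $\sigma\weight E$, and $\mathbf pE_i$ has density one at $\mathbf pz$ in the hyperplane. At such a point, all limit values of $r^{-n-1}\sigma(E\cap\B(z,r))$ lie between $(1+\ell)^{-n-1}\omega$ and $(1+\ell)^{n+1}\omega$. Now let $\ell\downarrow0$.
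\end{proof}

\subsection{Variational Solutions}\label{subsec:solutions}

The material of this subsection is in substance due to Weiss \cite{We}; see \cite{KW} for the stationary case. We give proofs because we need it for the following class.

\begin{definition}\label{def:solution}
A pair $(u,\chi)$ of functions on $J\times\R^n$, with energy density $\En=|\nabla u|^2+\chi$, is a \emph{variational solution} if the following four conditions hold.
\begin{enumerate}
\item[(V1)] $u\ge0$, $u$ is Lipschitz for $\rho$ on $I\times\R^n$ for each compact $I\subset J$, $u_t\in L^2_{\rm loc}$, and $u_t=\Delta u$ in $\{u>0\}$.
\item[(V2)] $\chi$ is measurable with values in $\{0,1\}$, and $\chi=1$ almost everywhere on $\{u>0\}$.
\item[(V3)] $\dv(2\nabla u\otimes\nabla u)-\nabla\En=2u_t\nabla u$ as distributions.
\item[(V4)] $\partial_t\En\le2\dv(u_t\nabla u)-2u_t^2$ as distributions.
\end{enumerate}
Our results are local in time, so we always assume that $u$ has one Lipschitz constant $L$ on $J\times\R^n$. In this subsection constants depend only on $n$ and $L$.
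\end{definition}

\begin{proposition}\label{prop:basic}
The distribution $\mu=\Delta u-u_t$ is a non-negative Radon measure supported in $\Gamma$, and
\begin{equation}\label{eq:basic}
(\Delta-\partial_t)u^2=2|\nabla u|^2,\qquad|\nabla\chi|\le L\mu .
\end{equation}
If $\B(z,2r)\subset J\times\R^n$, then
\begin{equation}\label{eq:growth}
\mu(\B(z,r))\le Cr^{n+1},\qquad\int_{\B(z,r)}u_t^2\le Cr^n .
\end{equation}
\end{proposition}

\begin{proof}
Let $h=h_\delta(u)$ and $h'=h_\delta'(u)$, where $h_\delta$ is smooth, non-decreasing, zero on $[0,\delta]$ and one on $[2\delta,\infty)$. As $u$ is caloric where it is positive,
\begin{align*}
\dv(h\nabla u)-hu_t&=h'|\nabla u|^2,\\
\dv(hu\nabla u)-huu_t&=h|\nabla u|^2+uh'|\nabla u|^2,\\
\dv(2h\nabla u\otimes\nabla u)-\nabla(h|\nabla u|^2)-2hu_t\nabla u&=h'|\nabla u|^2\nabla u .
\end{align*}
Let $\delta\downarrow0$, noting that $\nabla u$ and $u_t$ vanish almost everywhere on $\{u=0\}$. The first line gives $h'|\nabla u|^2\to\mu$, so $\mu\ge0$. The second gives the identity in \eqref{eq:basic}, using only (V1). By (V3) the left side of the third line tends to $\nabla\chi$, whence $|\nabla\chi|\le L\mu$. For \eqref{eq:growth}, test $\mu=(\Delta-\partial_t)(u-u(z))$ with a cutoff function, and test (V4) with its square.
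\end{proof}

\begin{proposition}[Compactness]\label{prop:compact}
Let $u_i\ge0$ be locally uniformly bounded and $L$-Lipschitz for $\rho$ on $J_i\times\R^n$, where the intervals $J_i$ exhaust $J$. Suppose either that the $(u_i,\chi_i)$ are variational solutions, or that $u_i$ solves \eqref{eq:eps} with $\varepsilon_i\downarrow0$ and $\chi_i=2\int_0^{u_i}\beta_{\varepsilon_i}$. Then there is a variational solution $(u,\chi)$ such that, along a subsequence, $u_i\to u$ locally uniformly, $\nabla u_i\to\nabla u$ in $L^2_{\rm loc}$, and $\chi_i\to\chi$ in $L^1_{\rm loc}$.
\end{proposition}

\begin{proof}
In the second case, differentiation shows that (V3) and (V4) hold, and $\mu_i=\beta_{\varepsilon_i}(u_i)$. So in both cases we have \eqref{eq:growth}, $|\nabla\chi_i|\le2L\mu_i$, and $(\Delta-\partial_t)u_i^2\ge2|\nabla u_i|^2$.

Pass to a subsequence for which $u_i\to u$ locally uniformly, with weak $L^2_{\rm loc}$ convergence of first derivatives. Then $u$ satisfies (V1), and hence the identity in \eqref{eq:basic}. It follows that $\limsup\int\varphi|\nabla u_i|^2\le\int\varphi|\nabla u|^2$ for test functions $\varphi\ge0$, so $\nabla u_i$ converges strongly.

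Together with the bound on $\nabla\chi_i$, this shows that spatial mollifications of $\En_i$ approximate $\En_i$ in $L^1_{\rm loc}$, uniformly in $i$. For a fixed mollifier, these mollifications and their spatial gradients are bounded. By (V4) their time derivatives are bounded above by a bounded sequence in $L^1_{\rm loc}$. They are therefore bounded in $BV_{\rm loc}$. Thus $\En_i$, and with it $\chi_i$, converges in $L^1_{\rm loc}$ along a subsequence.

Now (V3) and (V4) pass to the limit, and $\chi=1$ on $\{u>0\}$. In the second case $\mu_i\ge c(\delta)/\varepsilon_i$ on $\{\delta\le\chi_i\le1-\delta\}$. The measure of this set therefore tends to zero locally, and so $\chi\in\{0,1\}$.
\end{proof}

\begin{para}[Limits of \eqref{eq:eps}]\label{para:limits}
A solution of \eqref{eq:eps} with $0\le u_\varepsilon\le A$ on $\B(z,2r)$ and $\varepsilon\le1$ is Lipschitz for $\rho$ on $\B(z,r)$, with a constant depending only on $n$, $\beta$, $A$ and $r$; see \cite{CV,CLW}. So by \ref{prop:compact}, every limit of uniformly bounded non-negative solutions on $J\times\R^n$ is the first component of a variational solution. This covers the Cauchy problem with uniformly bounded non-negative data.
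\end{para}

\begin{lemma}[Clearing out]\label{lem:clear}
There is $\eta>0$ such that, if $\B(z,2r)\subset J\times\R^n$ and $\int_{\B(z,2r)}\chi\le\eta r^{n+2}$, then $u=0$ on $\B(z,r)$.
\end{lemma}

\begin{proof}
Put $a(\zeta,s)=s^{-n-2}\int_{\B(\zeta,s)}\chi$. We claim that $a(\zeta,s/2)\le Ca(\zeta,s)^{1+1/(n+2)}$ when $a(\zeta,s)$ is small. By scaling, take $\zeta=0$ and $s=1$, and write $a=a(0,1)$.

The Lipschitz bound and (V2) give $u\le Ca^{1/(n+2)}\chi$ almost everywhere in $\B(0,1)$. Hence
\[
|\nabla\chi|(\B(0,\tfrac12))\le L\mu(\B(0,\tfrac12))\le C\int_{\B(0,1)}u\le Ca^{1+1/(n+2)} .
\]
For a spatial cutoff function $\varphi$, (V4) gives $\frac d{dt}\int\En\varphi^2\,dx\le2\int|\nabla u|^2|\nabla\varphi|^2\,dx$. Since $\chi\le\En\le(1+L^2)\chi$, we get $\int_{|x|<1/2}\chi(t,x)\,dx\le Ca$ for almost all $|t|\le1/4$. For small $a$, the function $\chi(t,\cdot)$ thus vanishes on at least half of $\{|x|<1/2\}$. The Poincar\'e inequality in each slice proves the claim.

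If $\eta$ is small, iteration gives $a(\zeta,2^{-k}r)\to0$ for each $\zeta\in\B(z,r)$. By (V2), $u(\zeta)=0$.
\end{proof}

\begin{para}[Gaussian quantities]\label{para:gauss}
For $z=(t_0,x_0)$ and $t_0-\tau\in J$ we define, integrating in $x$ at time $t_0-\tau$,
\[
H=\|u\|^2_{z,\tau},\quad D=\int|\nabla u|^2G_z,\quad V=\int(1-\chi)G_z,\quad W=1+D-V-H .
\]
We write $H(z,\tau)$, and so on, when needed. By \eqref{eq:growth} and the Lipschitz bound, test functions with Gaussian decay in $x$ may be used in (V3), (V4) and \ref{prop:basic}. In particular $\mu\ge0$ gives
\begin{equation}\label{eq:sub}
u(z)\le\int(uG_z)(s,y)\,dy\qquad\text{for }s\in J,\ s<t_0.
\end{equation}
Also, for such vector fields $\xi$ and almost every time,
\begin{equation}\label{eq:stress}
\int(\En-1)\dv\xi-2\,\nabla u\cdot(\nabla\xi\,\nabla u)\,dx=2\int u_t\,\xi\cdot\nabla u\,dx .
\end{equation}
Let $\gamma$ be the standard Gaussian measure on $\R^n$, and put
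\[
\hat u(\tau,y)=(2\tau)^{-1/2}u(t_0-\tau,x_0+\sqrt{2\tau}\,y).
\]
Then $2\tau\partial_\tau\hat u$ is obtained from $Zu-u$ by the same rescaling, so
\begin{equation}\label{eq:hat}
\|\hat u\|^2_{L^2(\gamma)}=H,\qquad\|2\tau\partial_\tau\hat u\|_{L^2(\gamma)}=\|Zu-u\|,\qquad\tau H'=\langle u,Zu-u\rangle .
\end{equation}
\end{para}

\begin{theorem}[Monotonicity formula, cf.\ \cite{We}]\label{thm:mono}
As distributions in $\tau$,
\[
\langle u,Zu\rangle=D,\qquad\tau H'=D-H,\qquad\tau(D-V)'\ge\|Zu\|^2-D .
\]
Consequently $\tau W'\ge\|Zu-u\|^2$.
\end{theorem}

\begin{proof}
Take $z=0$. Multiplying the identity in \eqref{eq:basic} by $G$ and integrating in $x$ gives the first formula. With \eqref{eq:hat} this gives the second. Next use (V4), $G_t=-\Delta G$, and \eqref{eq:stress} with $\xi=\nabla G=-xG/2\tau$:
\begin{align*}
\frac d{dt}\int\En G&\le-2\int u_t^2G-4\int u_t\nabla u\cdot\nabla G-2\int\nabla u\cdot(\nabla^2G\,\nabla u)\\
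&=-2\int\Big(u_t-\frac{x\cdot\nabla u}{2\tau}\Big)^2G+\frac D\tau=\frac{D-\|Zu\|^2}{\tau}.
\end{align*}
As $\int\En G=1+D-V$, this is the third formula. Finally $\|Zu\|^2-2D+H=\|Zu-u\|^2$.
\end{proof}

From now on $W(z,\cdot)$ denotes the non-decreasing, right continuous representative.

\begin{para}[Blow-ups and density]\label{para:blowup}
Suppose $u(z)=0$, where $z=(t_0,x_0)$. Put
\[
u_{z,r}(t,x)=r^{-1}u(t_0+r^2t,x_0+rx),\qquad\chi_{z,r}(t,x)=\chi(t_0+r^2t,x_0+rx).
\]
A \emph{blow-up} at $z$ is a limit $(u_0,\chi_0)$ of these pairs, in the sense of \ref{prop:compact}, along a sequence $r_i\downarrow0$. Every such sequence has a subsequence along which the limit exists. Since $H(z,\cdot)\le C$, the density $\Theta(z)=\lim_{\tau\downarrow0}W(z,\tau)$ is finite.

For a blow-up, $W(0,\cdot)$ is constantly $\Theta(z)$. By \ref{thm:mono} we then have $Z_0u_0=u_0$ for $t<0$, so $D=H$ and
\[
\Theta(z)=\int(\chi_0G_0)(t,x)\,dx\in[0,1]\qquad\text{for almost all }t<0 .
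\]
If $u_0=0$ for $t<0$, then $\nabla\chi_0=0$ there, so $\Theta(z)\in\{0,1\}$. If $\Theta(z)=0$, then $\chi_0$ and $u_0$ vanish for $t<0$. In that case $u_0\equiv0$ by \eqref{eq:sub}, $\chi_0\equiv0$ by (V4), and $z\notin\Gamma$ by \ref{lem:clear}. We conclude that
\begin{equation}\label{eq:nondeg}
\liminf_{\tau\downarrow0}H(z,\tau)>0\qquad\text{if }z\in\Gamma\text{ and }\Theta(z)<1 .
\end{equation}
\end{para}

\section{Decay of the Frequency}\label{sec:frequency}

\begin{definition}\label{def:sigma}
We assume $u\not\equiv0$, and put $T=\sup\{t\in J:u(t,\cdot)\not\equiv0\}$. Then $\Gamma\subset\{t\le T\}$. By \eqref{eq:sub}, $u(t,\cdot)\not\equiv0$ for every $t<T$, so $H>0$ at all centres with $t\le T$. We define
\[
\Sigma=\{z=(t,x)\in J\times\R^n:t\le T,\ u(z)=0,\ \Theta(z)=1\},
\]
and, for $z\in\Sigma$,
\[
f(z,\tau)=\frac{W-1}{H}\ge0,\qquad q(z,\tau)=\frac{\|Zu-(1+f)u\|}{\sqrt H}.
\]
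\end{definition}

\begin{proposition}[Frequency formula]\label{prop:freq}
For $z\in\Sigma$ we have $\tau f'\ge q^2$ as distributions. Moreover, for almost all $\tau$,
\begin{equation}\label{eq:logH}
0\le\frac{\tau H'}H=\frac DH-1\le\frac{\|Zu-u\|}{\sqrt H}\le q+f .
\end{equation}
\end{proposition}

\begin{proof}
Let $F=1+f$, so that $FH=D-V$ almost everywhere. The function $H$ is positive and locally Lipschitz, so \ref{thm:mono} gives
\[
\tau F'H\ge\|Zu\|^2-D-F(D-H)=\|Zu-Fu\|^2+(F-1)(D-FH).
\]
The last term equals $fV\ge0$. For \eqref{eq:logH}, use $D-H=fH+V\ge0$, together with \eqref{eq:hat} and the Cauchy--Schwarz inequality.
\end{proof}

\begin{para}[Conventions]
Fix a compact set $K\subset J\times\R^n$, and $r_0>0$ with $\B(z,3r_0)\subset J\times\R^n$ for all $z\in K$. Put $\Sigma_K=\Sigma\cap K$. The function $H(\cdot,4r_0^2)$ is continuous and positive on $K\cap\{t\le T\}$, and $W\le1+L^2$. So there is $\Lambda_0>0$ with
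\[
f(z,\tau)\le\Lambda_0\qquad\text{for }z\in\Sigma_K,\ 0<\tau\le4r_0^2 .
\]
In statements about $\Sigma_K$, constants may depend on $(u,\chi)$, $K$ and $r_0$.
\end{para}

\begin{proposition}\label{prop:doubling}
There are constants $C$ and $R\ge1$ such that the following hold for $z\in\Sigma_K$ and $0<r\le r_0$.
\begin{enumerate}
\item[(i)] $H(z,\tau)\le H(z,\tau')\le C(\tau'/\tau)^CH(z,\tau)$ for $0<\tau\le\tau'\le4r_0^2$.
\item[(ii)] $u(\zeta)^2\le Cr^2H(z,r^2)(1+\rho(\zeta,z)/r)^C$ for all $\zeta\in J\times\R^n$.
\item[(iii)] $H(\zeta,r^2)\le CH(z,r^2)$ for $\zeta\in\Sigma_K\cap\B(z,2r)$.
\item[(iv)] $\mu(\B(z,r))\le Cr^{n+1}H(z,r^2)^{1/2}$.
\item[(v)] $\mu(\B(z,Rr))\ge R^{-1}r^{n+1}H(z,r^2)^{1/2}$ if $r\le r_0/R$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (i), integrate \eqref{eq:logH}, using $q\le1+q^2$ and $\int_0^{4r_0^2}q^2\,d\tau/\tau\le\Lambda_0$.

For (ii), let $s=\max\{r,\rho(\zeta,z)\}$. Suppose first that $s\le r_0$. At the time $4s^2$ before $z$, the kernel $G_\zeta$ has $\tau\in[3s^2,5s^2]$, so $\int G_\zeta^2/G_z\,dx\le C$. Then \eqref{eq:sub} and the Cauchy--Schwarz inequality give $u(\zeta)^2\le Cs^2H(z,4s^2)$, and we apply (i). If $s>r_0$, use $u(\zeta)\le Ls$ and the bound $H(z,r^2)\ge C^{-1}(r/r_0)^C$ from (i).

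Statements (iii) and (iv) follow from (ii), by integrating against $G_\zeta$ and by testing $\mu$ with a cutoff function.

Suppose (v) fails for each $R=j$, at $z_j$ and $r_j\le r_0/j$. Let $w_j=u_{z_j,r_j}/H(z_j,r_j^2)^{1/2}$. These functions have uniform polynomial growth by (ii), and the measures $(\Delta-\partial_t)w_j$ tend to zero locally. So on each ball, $w_j$ is the sum of a caloric function and a heat potential which tends to zero in $L^1$. A subsequence therefore converges in $L^1_{\rm loc}$ to a non-negative caloric function $w$ of polynomial growth on $\R\times\R^n$.

Such a function is a polynomial, and in fact a constant. Indeed its leading parabolically homogeneous part is non-negative and caloric. If that part had positive degree, it would vanish at the origin, and hence for $t<0$ by the mean value property. Thus $\|w\|_{0,\tau}^2=w^2/2\tau$ tends to zero as $\tau\to\infty$. But $\|w_j\|^2_{0,\tau}\ge1$ for $1\le\tau\le j^2$ by (i), and dominated convergence gives a contradiction.
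\end{proof}

The next lemma bounds the excess $W-1$ by the square of the derivatives of $u$ along a vertical hyperplane. It does not require $u$ to be close to a model solution. We write
\[
\Omega=(-2,-1)\times\R^n,\qquad\mathcal T(w)=\inf_{|e|=1}\int_\Omega(1+|x|^2)\big(w_t^2+|\nabla'w|^2\big)G_0 .
\]

\begin{lemma}\label{lem:identity}
If $\B(z,2r)\subset J\times\R^n$, then $W(z,r^2)-1\le C(n)\,\mathcal T(u_{z,r})$.
\end{lemma}

\begin{proof}
We may take $z=0$ and $r=1$. Given $e$, choose coordinates with $e=e_n$. We claim that, for almost every $\tau$,
\begin{multline}\label{eq:identity}
W-1+\|Zu-u\|^2+\int\Big[\frac{x_n^2}{2\tau}(1-\chi)+\Big(2-\frac{x_n^2}{2\tau}\Big)|\nabla'u|^2\Big]G\,dx\\
=\|x'\cdot\nabla'u+2tu_t\|^2 .
\end{multline}
To see this, take $\xi=x_nG\,e_n$ in \eqref{eq:stress}. This gives
\[
\int(\En-1)\Big(1-\frac{x_n^2}{2\tau}\Big)G-2\int(\partial_nu)^2G+2\langle x_n\partial_nu,Zu\rangle=0,
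\]
which we rewrite as
\begin{multline*}
D-V-2D+\int\Big[\frac{x_n^2}{2\tau}(1-\chi)+\Big(2-\frac{x_n^2}{2\tau}\Big)|\nabla'u|^2\Big]G\\
-\|x_n\partial_nu\|^2+2\langle x_n\partial_nu,Zu\rangle=0 .
\end{multline*}
The last two terms add up to $\|Zu\|^2-\|Zu-x_n\partial_nu\|^2$. Since $\|Zu\|^2-2D=\|Zu-u\|^2-H$, we obtain \eqref{eq:identity}.

Now discard the non-negative terms on the left of \eqref{eq:identity} other than $W-1$, integrate over $1<\tau<2$, and use the monotonicity of $W$.
\end{proof}

We shall control $\mathcal T$ through approximate homogeneity about several points, as in the cone splitting arguments of \cite{CN,NV}.

\begin{definition}
Let $0<\kappa\le1/2$. Points $z_i=(t_i,x_i)$, $i=0,\dots,n$, in a ball of radius $1$ are \emph{$\kappa$-independent} if $t_0\le t_i\le t_1$ for all $i$, and
\[
t_1-t_0\ge\kappa^2,\qquad|(z_1-z_0)\wedge\dots\wedge(z_n-z_0)|\ge\kappa^{2n}.
\]
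Here the norm is Euclidean. In a ball of radius $r$ the notion is defined by parabolic rescaling.
\end{definition}

\begin{lemma}\label{lem:select}
There is $N=N(n)$ with the following property. Every set $A\subset\B(a,r)$ can be covered by at most $N\kappa^{-n-2}$ balls of radius $\kappa r$. If $A$ contains no $\kappa$-independent points, then at most $N\kappa^{-n}$ such balls suffice.
\end{lemma}

\begin{proof}
Take $r=1$. The first statement is clear. The part of $\B(a,1)$ in a time interval of length $\kappa^2$ is covered by $C\kappa^{-n}$ balls of radius $\kappa$. So is the part within Euclidean distance $\kappa^2$ of an affine plane of dimension at most $n-1$. Indeed such a plane has an orthonormal basis in which at most one vector has a time component. We use a grid of mesh $\kappa^2$ in that direction, and of mesh $\kappa$ in the others.

If $A$ lies in no set of these two kinds, choose two points of $A$ whose times differ by at least $\kappa^2$. Then choose $n-1$ further points, each at Euclidean distance at least $\kappa^2$ from the affine span of the previous ones. Relabel so that $z_0$ is earliest and $z_1$ is latest. This does not change the norm of the wedge product.
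\end{proof}

\begin{lemma}[Splitting]\label{lem:split}
Let $z_0=0,z_1,\dots,z_n$ be $\kappa$-independent points in a ball of radius $1$. Write $G_i=G_{z_i}$ and $Z_i=Z_{z_i}$. Suppose $1\le p\le M$, $0<\epsilon\le1$, and $w\in W^{1,2}_{\rm loc}(\Omega)$ satisfies
\[
\int(w^2G_0)(t,x)\,dx\ge M^{-1}\ \text{ for almost all }t\in(-2,-1),
\]
\[
\int_\Omega(w^2+|\nabla w|^2)G_1\le M,\qquad\sum_{i=0}^n\int_\Omega(Z_iw-pw)^2G_i\le\epsilon .
\]
Then $\mathcal T(w)\le C(n,\kappa,M)\,\epsilon^{3/4}$.
\end{lemma}

\begin{proof}
Let $G_*=\min_iG_i$. We have $0\le t_i\le2$, $|x_i|\le2$ and $t_1\ge\kappa^2$. So there is $a=a(\kappa)>0$ such that
\begin{equation}\label{eq:weights}
G_*\ge C^{-1}e^{-C|x|}G_0,\qquad G_1\ge C^{-1}e^{a|x|^2}G_0\qquad\text{on }\Omega .
\end{equation}

Note that $Z_0-Z_i=2t_i\partial_t+x_i\cdot\nabla$. The vectors $(2t_i,x_i)$ span a hyperplane. Since $t_1\ge\kappa^2$, this hyperplane has a normal $(c,e)$ with $|e|=1$ and $|c|\le\kappa^{-2}$. Put $Y=\partial_t-c\,\partial_e$. By independence, $Y$ and the components of $\nabla'$ are linear combinations of the $Z_0-Z_i$ with bounded coefficients. Hence
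\begin{equation}\label{eq:wave}
\int_\Omega\big((Yw)^2+|\nabla'w|^2\big)G_*\le C\epsilon .
\end{equation}

We next show that $|c|\le C\sqrt\epsilon$. By \eqref{eq:weights}, the integral of $w^2G_0$ over $\Omega\cap\{|x|>s\}$ is at most $Ce^{-as^2}$. So there is a non-negative $\varphi\in C_c^\infty(\Omega)$, depending only on $n$, $\kappa$ and $M$, such that $U=w^2$ satisfies $\int U\varphi\ge1$. Let $b=x\cdot e+2ct$, so that
\[
Z_0=b\,\partial_e+x'\cdot\nabla'+2tY,\qquad Yb=c .
\]
By \eqref{eq:wave} and the hypotheses, the functions $g_1=YU$ and $g_2=b\,\partial_eU-2pU$ have norm at most $C\sqrt\epsilon$ in $L^1(\spt\varphi)$. As distributions,
\[
c\,\partial_eU=Yg_2-b\,\partial_eg_1+2pg_1 .
\]
Testing with $b\varphi$ gives $|c\int(2pU+g_2)\varphi|\le C\sqrt\epsilon$. Since $|c|\le\kappa^{-2}$ and $p\int U\varphi\ge1$, we get $|c|\le C\sqrt\epsilon$.

Let $Q=w_t^2+|\nabla'w|^2$. From $w_t=Yw+c\,\partial_ew$ and \eqref{eq:wave} we obtain $\int_\Omega QG_*\le C\epsilon$. On the other hand,
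\[
2(t_1-t)|w_t|\le|Z_1w-pw|+p|w|+|x-x_1||\nabla w|,
\]
so $\int_\Omega Q(1+|x|^2)^{-1}G_1\le C$. Finally \eqref{eq:weights} gives
\[
(1+|x|^2)G_0\le C\,G_*^{3/4}\big((1+|x|^2)^{-1}G_1\big)^{1/4},
\]
and H\"older's inequality finishes the proof.
\end{proof}

\begin{proposition}\label{prop:drop}
For each $0<\kappa\le1/2$ there is $\delta>0$, with $\delta\Lambda_0^{1/3}\le1/2$, such that the following holds. For every ball $\B(a,r)$ with $r\le r_0$, and every $0<\Lambda\le\Lambda_0$, the set
\[
\{z\in\Sigma_K\cap\B(a,r):\ \Lambda-\delta\Lambda^{4/3}\le f(z,r^2)\le f(z,4r^2)\le\Lambda\}
\]
can be covered by at most $N\kappa^{-n}$ balls of radius $\kappa r$.
\end{proposition}

\begin{proof}
If not, the set contains $\kappa$-independent points $z_0,\dots,z_n$, by \ref{lem:select}. Let $h=H(z_0,r^2)$, $w=u_{z_0,r}/\sqrt h$ and $p=1+\Lambda$. We check the hypotheses of \ref{lem:split} for $w$ and the rescaled points. The constants below do not depend on $\delta$, $\Lambda$ or $r$.

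Seen from each $z_i$, the slab $\Omega$ corresponds to values of $\tau$ in $[r^2,4r^2]$. For these values $C^{-1}h\le H(z_i,\tau)\le Ch$, by \ref{prop:doubling}(i) and (iii). Also $|f(z_i,\tau)-\Lambda|\le\delta\Lambda^{4/3}$, which we may assume to be at most $1$. By \ref{prop:freq},
\[
\int_{r^2}^{4r^2}q(z_i,\tau)^2\,\frac{d\tau}\tau\le\delta\Lambda^{4/3}.
\]
At each centre we have $\|Zu-pu\|\le\sqrt H\,(q+|f-\Lambda|)$, and $D\le H(1+q+f)$ by \eqref{eq:logH}. So for small $\delta$, Lemma \ref{lem:split} applies with a fixed $M$ and with $\epsilon=C\delta\Lambda^{4/3}$. Together with \ref{lem:identity} it gives
\[
\frac\Lambda2\le f(z_0,r^2)=\frac{W(z_0,r^2)-1}h\le C\,\mathcal T(w)\le C\delta^{3/4}\Lambda .
\]
This is false if $\delta$ is small.
\end{proof}

\begin{proposition}\label{prop:count}
For each $0<\alpha\le1$ there are $0<\kappa\le1/2$ and $C_\alpha<\infty$ such that the following holds. Let $r\le r_0$, $k\ge1$ and $r_k=\kappa^kr$. Then for every $a$, the set
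\[
A_k=\{z\in\Sigma_K\cap\B(a,r):f(z,r_k^2)>C_\alpha k^{-3}\}
\]
can be covered by at most $4^{-k}\kappa^{-k(n+\alpha)}$ balls of radius $r_k$.
\end{proposition}

\begin{proof}
Choose $\kappa$ with $2N\kappa^{\alpha/2}\le1/4$, and take $\delta$ from \ref{prop:drop}. Starting from $\Lambda_0$, define $\Lambda_{m+1}=\Lambda_m-\delta\Lambda_m^{4/3}$. Then $\Lambda_{m+1}^{-1/3}\ge\Lambda_m^{-1/3}+\delta/3$, so $0<\Lambda_m\le(3/\delta m)^3$ for $m\ge1$.

Write $s_j=\kappa^jr$ for $j\ge0$. To each $z\in\Sigma_K\cap\B(a,r)$ attach integers $m_0=0,m_1,m_2,\dots$ by the rule
\[
m_{j+1}=\begin{cases}m_j+1&\text{if }f(z,s_j^2)<\Lambda_{m_j+1},\\ m_j&\text{otherwise.}\end{cases}
\]
Since $f$ is monotone and $4s_{j+1}^2\le s_j^2$, induction gives $f(z,4s_j^2)\le\Lambda_{m_j}$ for all $j$.

Fix one of the $2^k$ possible sequences $(m_0,\dots,m_k)$, and consider the points which have this sequence. Those in a given ball of radius $s_j$, with $j<k$, can be covered by $N\kappa^{-n-2}$ balls of radius $s_{j+1}$. If $m_{j+1}=m_j$, then $N\kappa^{-n}$ balls suffice, by \ref{prop:drop} with $\Lambda=\Lambda_{m_j}$. So all these points are covered by $N^k\kappa^{-nk-2m_k}$ balls of radius $r_k$.

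It follows that $\{m_k\le\alpha k/4\}$ is covered by at most $(2N\kappa^{-n-\alpha/2})^k\le4^{-k}\kappa^{-k(n+\alpha)}$ balls of radius $r_k$. At every other point, $f(z,r_k^2)\le\Lambda_{m_k}\le(12/\delta\alpha)^3k^{-3}$.
\end{proof}

\begin{lemma}\label{lem:dini}
Let $z\in\Sigma_K$, $r\le r_0$ and $r_k=\kappa^kr$. Suppose $f(z,r_k^2)\le Mk^{-3}$ for $1\le k\le l$. Then
\[
\int_{r_l^2}^{r^2}(q+f)\,\frac{d\tau}\tau\le C(M,\kappa,\Lambda_0).
\]
\end{lemma}

\begin{proof}
For $k=2^j<l$, consider the part of the range of integration which lies in $[r_{2k}^2,r_k^2]$. Its measure for $d\tau/\tau$ is at most $2k\log(1/\kappa)$. On it $f\le Mk^{-3}$, and $\int q^2\,d\tau/\tau\le Mk^{-3}$ by \ref{prop:freq}. By the Cauchy--Schwarz inequality it contributes at most $C/k$, and these bounds are summable in $j$. The interval $[r_1^2,r^2]$ is treated in the same way, using $f\le\Lambda_0$.
\end{proof}

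\begin{theorem}\label{thm:unique}
There is a set $S_1\subset\Sigma$ with $\dim_\rho S_1\le n$ such that, for each $z\in\Sigma\setminus S_1$, we have $\lim_{\tau\downarrow0}H(z,\tau)>0$, and all blow-ups of $u$ at $z$ agree for $t<0$.
\end{theorem}

\begin{proof}
Let $S_1$ be the set of $z\in\Sigma$ for which $\int(q+f)\,d\tau/\tau$ diverges at $\tau=0$. Fix $K$, $\alpha$ and a ball $\B(a,r)$ as in \ref{prop:count}. By \ref{lem:dini}, each point of $S_1\cap K\cap\B(a,r)$ lies in infinitely many $A_k$. The radii of the balls covering $A_k$, raised to the power $n+\alpha$, have sum at most $4^{-k}r^{n+\alpha}$. Hence $\Hm_\rho^{n+\alpha}(S_1)=0$ for every $0<\alpha\le1$.

Let $z\in\Sigma\setminus S_1$. By \eqref{eq:logH}, $\log H(z,\tau)$ has a finite limit as $\tau\downarrow0$. By \eqref{eq:hat} and \eqref{eq:logH}, $\|\partial_\tau\hat u\|_{L^2(\gamma)}$ is integrable near $0$. So $\hat u(\tau,\cdot)$ has a limit $v$ in $L^2(\gamma)$, and every blow-up satisfies $u_0(-\tau,\sqrt{2\tau}\,y)=\sqrt{2\tau}\,v(y)$.
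\end{proof}

\begin{theorem}\label{thm:minkowski}
For $0<s\le1$, the set $\Sigma_K$ can be covered by $Cs^{-n-1}$ balls of radius $s$. In particular $\Hm_\rho^{n+1}(\Sigma_K)<\infty$.
\end{theorem}

\begin{proof}
Take $\alpha=1$ in \ref{prop:count}, and $R$ as in \ref{prop:doubling}. Let $P_l$ be the least number such that, for all $a$ and all $r\le r_0/(R+2)$, the set $\Sigma_K\cap\B(a,r)$ can be covered by at most $P_l\kappa^{-l(n+1)}$ balls of radius $\kappa^lr$. Clearly $P_0\le1$. It suffices to show that the $P_l$ are bounded.

Fix such a ball and $l\ge1$. For $1\le k\le l$, we cover $A_k$ as in \ref{prop:count} and apply the definition of $P_{l-k}$ in each ball of the cover. This covers $A_k$ by at most $4^{-k}P_{l-k}\kappa^{-l(n+1)}$ balls of radius $r_l$.

Let $A$ be the set of points of $\Sigma_K\cap\B(a,r)$ outside $A_1\cup\dots\cup A_l$. If it is not empty, fix $z_*\in A$. For $z\in A$, Lemma \ref{lem:dini}, \eqref{eq:logH} and \ref{prop:doubling}(iii) give
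\[
H(z,r_l^2)\ge cH(z,r^2)\ge cH(z_*,r^2),
\]
where $c$ denotes positive constants independent of $l$, $a$ and $r$. By \ref{prop:doubling}(v), (iv) and (i),
\[
\mu(\B(z,Rr_l))\ge c\,r_l^{n+1}H(z_*,r^2)^{1/2},\qquad\mu(\B(z_*,(R+2)r))\le Cr^{n+1}H(z_*,r^2)^{1/2}.
\]
As $z$ ranges over a maximal $r_l$-separated subset of $A$, the balls $\B(z,Rr_l)$ have bounded overlap and lie in $\B(z_*,(R+2)r)$. So this subset has at most $C\kappa^{-l(n+1)}$ points. Altogether
\[
P_l\le C+\sum_{k=1}^l4^{-k}P_{l-k}\le C+\tfrac13\max_{j<l}P_j,
\]
and the $P_l$ are bounded.
\end{proof}

\section{Blow-ups and Parabolic Rectifiability}\label{sec:final}

\begin{para}[Static blow-ups]\label{para:static}
Let $S_2$ be the set of $z\in\Gamma$ with $\limsup_{r\downarrow0}r^{-n}\int_{\B(z,r)}u_t^2>0$. By \ref{para:measures} it is a countable union of sets of finite $\Hm^n_\rho$ measure, so $\dim_\rho S_2\le n$. If $z\in\Gamma\setminus S_2$, then every blow-up $u_0$ at $z$ is independent of $t$ on all of $\R\times\R^n$. By \ref{para:blowup} it is also homogeneous of degree one in $x$.
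\end{para}

\begin{para}[Flat solutions]\label{para:flat}
Suppose $(u_0,\chi_0)$ is a variational solution with $u_0=a(x\cdot e)^++b(x\cdot e)^-$, where $a>0$ and $b\ge0$. The $e$ component of (V3) says that $(\partial_eu_0)^2-\chi_0$ does not depend on $x\cdot e$. So $b^2-\chi_0=a^2-1$ almost everywhere on $\{x\cdot e<0\}$. By (V2) there are two cases. If $b>0$, then $a=b$ and $\chi_0=1$. If $b=0$, then $a=1$ and $\chi_0=\mathbf 1_{\{x\cdot e>0\}}$. A point with such a blow-up has density $1$ in the first case, and $1/2$ in the second.
\end{para}

The following lemma is a form of stratification; compare \cite{Wh}.

\begin{lemma}\label{lem:strat}
Let $S_3$ be the set of $z\in\Gamma$ with $\liminf_{\tau\downarrow0}H(z,\tau)>0$ and $\liminf_{r\downarrow0}\mathcal T(u_{z,r})>0$. Then $\dim_\rho S_3\le n$.
\end{lemma}

\begin{proof}
Fix $0<\kappa\le1/2$. For each positive integer $M$ let $\delta_M>0$ be a number to be chosen. Let $A_{M,j}$ be the set of $z\in\Gamma$ such that $\B(z,3/j)\subset J\times\R^n$ and, for all $r\le1/j$,
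\[
H(z,4r^2)\ge M^{-1},\qquad\mathcal T(u_{z,r})\ge M^{-1},\qquad W(z,4r^2)-\Theta(z)\le\delta_M .
\]
These countably many sets cover $S_3$.

Suppose $A_{M,j}$ contains $\kappa$-independent points $z_0,\dots,z_n$ in a ball of radius $r\le1/j$. By \ref{thm:mono} and the Lipschitz bound, \ref{lem:split} applies to $w=u_{z_0,r}$ with $p=1$ and $\epsilon=C\delta_M$. It gives $M^{-1}\le C(n,\kappa,M,L)\,\delta_M^{3/4}$. We choose $\delta_M$ so small that this is false.

We may then apply \ref{lem:select} to $A_{M,j}$ at all small scales. This gives $\dim_\rho S_3\le n+\log N/\log(1/\kappa)$. Now let $\kappa\downarrow0$.
\end{proof}

\begin{theorem}\label{thm:dimension}
We have $\dim_\rho S\le n$.
\end{theorem}

\begin{proof}
We show that $S\subset S_1\cup S_2\cup S_3$. Let $z\in\Gamma$ lie in none of these three sets. By \eqref{eq:nondeg} and \ref{thm:unique}, $\liminf_{\tau\downarrow0}H(z,\tau)>0$. So no blow-up of $u$ at $z$ vanishes identically, and $\mathcal T(u_{z,r_i})\to0$ for some $r_i\downarrow0$. A subsequence yields a blow-up $(u_0,\chi_0)$ and a unit vector $e$ with $\nabla'u_0=0$ on $\Omega$. By \ref{para:static}, after changing the sign of $e$ if necessary, this blow-up is as in \ref{para:flat}.

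If $b=0$, then $z\in\Gamma_1$. Otherwise $u_0=a|x\cdot e|$ and $z\in\Sigma\setminus S_1$. Every blow-up then agrees with $u_0$ for $t<0$, by \ref{thm:unique}, and so for all $t$, by \ref{para:static}. Its second component is $1$, by (V2). Thus $z\in\Gamma_2$.
\end{proof}

On $\Gamma_1$ we use approximate continuity in space-time, following \cite{LW}.

\begin{lemma}\label{lem:onesided}
We have $\sigma\weight\Gamma_1\le C\mu$, and the blow-up is unique at $\sigma$ almost every point of $\Gamma_1$.
\end{lemma}

\begin{proof}
The measures $(\Delta-\partial_t)u_{z,r}$ converge weakly along any blow-up sequence. So $\limsup_{r\downarrow0}r^{-n-1}\mu(\B(z,r))\ge\omega$ on $\Gamma_1$, and the first claim follows from \ref{para:measures}.

By \eqref{eq:basic}, $\nabla\chi=\nu\mu$ for a bounded Borel vector field $\nu$. By the first claim, \ref{para:measures} and \ref{para:static}, $\sigma$ almost every $z\in\Gamma_1$ lies outside $S_2$ and is a Lebesgue point of $\nu$ for $\mu$. Fix such a point. By \eqref{eq:growth},
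\[
|\nabla\chi-\nu(z)\mu|(\B(z,r))=o(r^{n+1}).
\]
Hence every blow-up at $z$ satisfies $\nabla\chi_0=\nu(z)\Delta u_0$. One blow-up is $((x\cdot e)^+,\mathbf 1_{\{x\cdot e>0\}})$, so $\nu(z)=e$.

Now let $(u_0,\chi_0)$ be any blow-up at $z$. As $\Theta(z)=1/2$, we have $u_0\not\equiv0$. Since $u_0\ge0=u_0(0)$, the measure $\Delta u_0\ge0$ is not zero. So for almost every $t$, $\chi_0(t,\cdot)$ is a non-constant, non-decreasing function of $x\cdot e$ with values in $\{0,1\}$. It therefore equals $\mathbf 1_{\{x\cdot e>b\}}$ for some $b$, and $\Delta u_0=\Hm^{n-1}\weight\{x\cdot e=b\}$. Homogeneity forces $b=0$. The function $u_0-(x\cdot e)^+$ is then harmonic, and by (V2) it vanishes on a half-space. So it is zero.
\end{proof}

\textbf{Theorem \ref{thm:B}} follows from \ref{thm:dimension}, \eqref{eq:slice} and \ref{lem:onesided}. The remaining two statements give \textbf{Theorem \ref{thm:A}} and \textbf{Theorem \ref{thm:C}}.

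\begin{theorem}\label{thm:rect}
The measure $\sigma\weight\Gamma$ is locally finite, and $\Gamma$ is parabolic $(n+1)$-rectifiable.
\end{theorem}

\begin{proof}
We have $\Gamma_2\subset\Sigma$ and $\sigma(S)=0$. So local finiteness follows from \ref{thm:minkowski} and \ref{lem:onesided}.

Let $E$ be the set of points of $\Gamma_1\cup\Gamma_2$ with a unique blow-up, so that $\sigma(\Gamma\setminus E)=0$. Let $z\in E$, with blow-up $(u_0,\chi_0)$ and direction $e$. We verify the hypothesis of \ref{lem:cone} at $z$. If it fails, there are $\zeta_j\in\Gamma$, with $r_j=\rho(\zeta_j,z)\downarrow0$, whose rescalings about $z$ by $r_j$ converge to a point $(s,y)$ with $y\cdot e\ne0$.

By uniform convergence $u_0(s,y)=0$. So $z\in\Gamma_1$ and $y\cdot e<0$. But then $\chi_{z,r_j}\to0$ in $L^1$ on a ball about $(s,y)$. By \ref{lem:clear}, $u$ vanishes near $\zeta_j$ for large $j$. This contradicts $\zeta_j\in\Gamma$.
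\end{proof}

\begin{corollary}
We have
\[
\mu=\sigma\weight\Gamma_1+2\theta\,\sigma\weight\Gamma_2=\big(\Hm^{n-1}\weight\Gamma_1(t)+2\theta\,\Hm^{n-1}\weight\Gamma_2(t)\big)\,dt,
\]
and $\chi=\mathbf 1_{\{u>0\}}$ almost everywhere on $\{t<T\}$.
\end{corollary}

\begin{proof}
By \ref{prop:basic}, $\mu$ is absolutely continuous with respect to the Radon measure $\sigma\weight\Gamma$. At a point $z$ of the set $E$ in the previous proof, $r^{-n-1}\mu(\B(z,r))$ tends to $\omega$ if $z\in\Gamma_1$, and to $2\theta(z)\omega$ if $z\in\Gamma_2$. Both formulas for $\mu$ now follow from \ref{thm:rect}, \ref{lem:area} and differentiation of measures.

The set $\Gamma$ has Lebesgue measure zero. So if the last claim fails, then $\{\chi=1\}$ has a density point $z$ in the interior of $\{u=0\}\cap\{t<T\}$. The blow-up at $z$ is $(0,1)$, so $z\in\Sigma$. By \ref{prop:doubling}(i), $H(z,\tau)\ge c\tau^C$ for small $\tau$. But $u$ vanishes near $z$, so $H(z,\tau)\le Ce^{-c/\tau}$, a contradiction.
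\end{proof}

\end{document}
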